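\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Toric periods and their signs]{The equidistribution of toric periods and their signs over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

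\begin{abstract}
Waldspurger's formula determines a real toric period of a cusp form on $PGL_2$ up to sign, and the signs are conjectured to be equidistributed. We prove this over function fields in the limit $q\to\infty$, and we find the whole limiting distribution. A normalized period behaves like the trace of a random element of a spin group on the spinor module, and the periods of different forms are independent. We let either the discriminant or the ring class character vary. For the second family we prove the Katz--Sarnak law for anticyclotomic twists of conjugate self-dual Galois representations of any rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

There are three theorems. The first two describe toric periods, as the discriminant varies and as the character varies. The third describes the $L$-functions of the second family, for representations of any rank. After stating them we discuss the problem they answer, the earlier work, and the method.

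Let $k=\mathbb F_{q_0}$ have odd characteristic, and write $q=q_0^n$. Let $X/k$ be a smooth projective geometrically connected curve of genus $g$, with function field $F$. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, to which all weights refer. Galois representations are continuous and finitely ramified. All $L$-functions are taken after extending the constants to $\Fq$.

Fix a line bundle $\cL$ of degree $\delta$ on $X$. A section $D$ of $\cL^{2}$ over $\Fq$ with at least one simple zero defines a double cover $\nu:Y_D\to X_{\Fq}$ by $y^2=D$, and a quadratic character $\eta_D$. The curve $Y_D$ is singular at the multiple zeros of $D$. It plays the role of the quadratic order of discriminant $D$, and its class group is the finite group
\[\Cl(D)=\Pic(Y_D)/\nu^*\Pic(X_{\Fq}).\]

Let $\rho_1,\dots,\rho_r$ be two-dimensional representations of $\Gal(F)$ that are geometrically irreducible, pure of weight $0$, and of trivial determinant. For instance, they may come from non-isotrivial elliptic curves. Let $\fn_i$ be the conductor of $\rho_i$. For each $q$, the Langlands correspondence \cite{Laf} attaches to $\rho_i$ a newform $\phi_i$ on $PGL_2$ over $F\Fq$. It is a function of pairs $\cE'\subset\cE$ of rank two bundles with $\cE/\cE'\cong\cO_{\fn_i}$, invariant under twisting by line bundles. We normalize it by its Fourier expansion \eqref{fourier}, which makes it real-valued.

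Let $\fn$ be the least common multiple of the $\fn_i$, and fix a generator $u$ of $\cL|_{\fn}$ over $k$. If $D\equiv u^2\bmod\fn$, the equation $y=u$ lifts $\fn_i$ to a divisor $\mathfrak N_i$ on $Y_D$. For a character $\chi$ of $\Cl(D)$, the \emph{toric period} is
\[P_i(D,\chi)=\sum_{M\in\Cl(D)}\phi_i\bigl(\nu_*M(-\mathfrak N_i)\subset\nu_*M\bigr)\,\chi(M).\]

Finally, let $\Delta_N$ be the character of the spinor module of the compact group $\Spin(N)$, multiplied by $\sqrt2$ when $N$ is odd. On the maximal torus it equals $2^{N/2}\prod_j\cos(\theta_j/2)$. If $\bar h$ is the image of $h$ in $SO(N)$, then
\[\Delta_N(h)^2=\det(1+\bar h),\qquad \Delta_N(-h)=-\Delta_N(h).\]

\begin{theorem}\label{thm-D}
Assume that the $\rho_i$ are pairwise geometrically non-isomorphic and that $2\delta\ge 2g+\deg\fn+7$. Put $N_i=4g-4+4\delta+\deg\fn_i$. Let $q\to\infty$ through the powers of $q_0$ for which every $L(1/2,\rho_i)$ is nonzero. Choose $D$ uniformly among the squarefree sections of $\cL^2$ over $\Fq$ with $D\equiv u^2\bmod\fn$.

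Then there are constants $c_{i,q}>0$ such that
\[\left(\frac{P_1(D,1)}{c_{1,q}},\dots,\frac{P_r(D,1)}{c_{r,q}}\right)\longrightarrow\bigl(\Delta_{N_1}(h_1),\dots,\Delta_{N_r}(h_r)\bigr)\]
in distribution, where the $h_i$ are independent Haar-random elements of $\Spin(N_i)$. In particular, each of the $2^r$ sign patterns occurs for a proportion of $D$ tending to $2^{-r}$.
\end{theorem}

The condition on $q$ is necessary, since $P_i(D,1)=0$ for every $D$ when $L(1/2,\rho_i)=0$.

For the next two theorems, fix $D$ over $k$ with a simple zero at a rational point $\infty$. Its other zeros may have any multiplicities. Let $E$ be the function field of $Y_D$, let $\sigma$ be the involution, and write $\infty$ also for the point of $Y_D$ above $\infty$. A \emph{ring class character} is a character of $\Cl(D)$, formed over $\Fq$, that is trivial on the class of $\infty$.

\begin{theorem}\label{thm-chi}
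Assume that $\delta\ge6$, that $D\equiv u^2\bmod\fn$, and that the restrictions of the $\rho_i$ to $\Gal(E)$ are geometrically irreducible and pairwise geometrically non-isomorphic. Put $N_i=8g-8+4\delta+2\deg\fn_i$. Choose a ring class character $\chi$ uniformly, and let $q\to\infty$.

Then there are constants $c_{i,q}>0$ such that $(|P_i(D,\chi)|/c_{i,q})_i$ converges in distribution to $(|\Delta_{N_i}(h_i)|)_i$, with independent Haar-random $h_i\in\Spin(N_i)$. Every subsequential limiting distribution of $(P_i(D,\chi)/c_{i,q})_i$ is invariant under changing the sign of any one coordinate. If the $\rho_i$ are unramified, the periods are real, and this vector converges in distribution to $(\Delta_{N_i}(h_i))_i$.
\end{theorem}

Let $\tau$ be a geometrically irreducible representation of $\Gal(E)$. The Asai representation $\As\tau$ extends $\tau\otimes\tau^\sigma$ to $\Gal(F)$, with trace $\tr\tau(h^2)$ at each $h\notin\Gal(E)$. We call $\tau$ \emph{conjugate self-dual of sign $\epsilon$} if $\As\tau$ contains a line that is fixed by $\Gal(E)$ and on which the other elements act by $\epsilon$. The restrictions of the $\rho_i$ have sign $-1$, and ring class characters have sign $+1$.

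\begin{theorem}\label{thm-L}
Assume that $\delta\ge6$. Let $\tau_1,\dots,\tau_r$ be representations of $\Gal(E)$ that are pure of weight $0$, geometrically irreducible, pairwise geometrically non-isomorphic, and conjugate self-dual of signs $\epsilon_i$.

Then there are integers $N_i$ such that, for all but a proportion $o(1)$ of ring class characters $\chi$,
\[L(s,\tau_i\otimes\chi)=\det\bigl(1-q^{1/2-s}\Theta_i(\chi)\bigr)\quad\text{with}\quad\Theta_i(\chi)\in K_i=\begin{cases}USp(N_i)&\epsilon_i=1,\\ O(N_i)&\epsilon_i=-1.\end{cases}\]
Let $f$ be a continuous class function on $\prod_iK_i$, and let $f^\circ$ be the function obtained by averaging $f$ over each connected component. Then the mean of $(f-f^\circ)(\Theta_1(\chi),\dots,\Theta_r(\chi))$ over these $\chi$ tends to $0$ as $q\to\infty$.
\end{theorem}

There is no local condition on the $\tau_i$. It follows that, for almost all $\chi$, each of these $L$-functions vanishes at $s=1/2$ only to the order forced by its root number.

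Over $\mathbb Q$, toric periods with trivial character are essentially the Fourier coefficients, at fundamental discriminants, of forms of half-integral weight. Bruinier and Kohnen \cite{BK} suggested that the signs of such coefficients are equidistributed. Suzuki, Wakatsuki and Yokoyama \cite{SWY} conjectured that toric periods on definite quaternion algebras are symmetrically distributed. The random matrix model of \cite{CKRS} predicts the absolute values. About the signs, it is known that they change infinitely often \cite{SWY}, and, under the generalized Riemann hypothesis, a positive proportion of the time \cite{LR}. We know of no earlier equidistribution theorem for them over any global field. Theorem \ref{thm-D} settles the function field form of the problem for $PGL_2$ in the Katz--Sarnak limit $q\to\infty$. It says nothing about number fields, or about $\delta\to\infty$ with $q$ fixed.

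For one form, the distribution of absolute values in Theorem \ref{thm-D} essentially follows from Waldspurger's formula \cite{Wal,CW} and Katz's work on quadratic twists \cite{KatzT}. The cases of Theorem \ref{thm-L} that we know in the literature have rank one: super-even characters of $\Fq[t]$ \cite{KatzRW}, and class group characters of hyperelliptic curves, due to Katz and presented in \cite{FFK}. The idea that a square root of a central value should come from a spinor module appears in the geometric Langlands program \cite{Lys,BZSV}. We do not use those constructions.

The proof has two parts. We first determine the monodromy of the $L$-functions from an eighth moment, and prove independence from a mixed fourth moment. This is the technique that Katz \cite{KatzKR} and Sawin \cite[Section 5]{Saw} used for unitary families. It depends on the classification of finite simple groups through \cite{GT}. We then show that the period is a linear combination of characters of a possibly larger monodromy group. Its squared absolute value is $\det(1-\Theta)$, and unique factorization on $\Spin(N)$ forces any such function to be odd under the kernel of $\Spin(N)\to SO(N)$. We never need to identify the larger group.

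\section{Preliminaries}

We treat two families in parallel. In \emph{case} (D), $Z_q$ is the set of discriminants in Theorem \ref{thm-D}. In \emph{case} (C), $Z_q$ is the set of ring class characters and the $\tau_i$ are as in Theorem \ref{thm-L}. When we discuss periods in case (C), $\tau_i$ is the restriction of $\rho_i$.

\emph{Almost all} $z\in Z_q$ means all but a proportion $o(1)$. If a function is defined, and bounded independently of $q$, for almost all $z$, we write $\E$ for its mean over such a set. This is well defined up to $o(1)$.

\subsection{Class field theory}

In this subsection $D$ is fixed as in case (C). Let $Y=Y_D$, with smooth locus $Y^\circ$ and normalization $\widetilde Y$. Let $\fc=\sum_vc_vv$, where $c_v=\lfloor\operatorname{ord}_v(D)/2\rfloor$, and put
\[G=\Pic^0_Y/\nu^*\Pic^0_X.\]
This is a connected commutative algebraic group of dimension $g-1+\delta\ge5$.

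\begin{lemma}\label{relations}
Pullback from $\Pic(X)$ to $\Pic(\widetilde Y)$ is injective, and $Z_q$ is the character group of $G(\Fq)$. For $m\le4$ and $y_1,\dots,y_{2m}\in Y^\circ(\bar k)$, we have $\sum_a[y_a-\infty]=0$ in $G$ if and only if the $y_a$ can be arranged in pairs $(y,\sigma y)$.
\end{lemma}

\begin{proof}
We have $H^0(Y,\nu^*\cM)=H^0(X,\cM)\oplus H^0(X,\cM\otimes\cL^{-1})$, and the second term vanishes if $\deg\cM<\delta$. The same formula holds on $\widetilde Y$ with $\cL(-\fc)$ in place of $\cL$, and this bundle has positive degree. Taking $\deg\cM=0$ gives injectivity on points. The kernel is killed by $2$, so it is also trivial as a group scheme. Lang's theorem now gives $\Cl(D)=G(\Fq)\times\{0,\infty\}$.

If the sum vanishes, then $\cO(\sum y_a)\cong\nu^*\cM$ with $\deg\cM=m<\delta$. Every section of this bundle comes from $X$, so $\sum y_a$ is the pullback of a divisor. The converse is clear.
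\end{proof}

Let $T=\operatorname{Res}_{E/F}\mathbb G_m/\mathbb G_m$. For a place $v$ of $F\Fq$, let $U_v(c)\subset T(F_v)$ be the image of the units of the order $\cO_v+\varpi_v^c\cO_{E_v}$. Then $\Cl(D)$ is the quotient of $T(\mathbb A)$ by $T(F\Fq)$ and $\prod_vU_v(c_v)$. By the injectivity in Lemma \ref{relations}, $T(F\Fq)$ meets $\prod_vU_v(0)$ trivially. These facts hold equally for the discriminants in case (D).

Call $\chi$ \emph{primitive} if it is nontrivial on $U_v(c_v-1)$ for each $v\mid\fc$. Its conductor as a Hecke character is then $\nu^*\fc$. Since $[U_v(c_v-1):U_v(c_v)]\ge q-1$, the imprimitive characters have proportion $O(1/q)$.

\begin{lemma}\label{degree}
For almost all $\chi$, $L(s,\tau_i\otimes\chi)$ is a polynomial in $q^{-s}$ of degree at least $(4g-4+2\delta)\dim\tau_i\ge8$.
\end{lemma}

\begin{proof}
Because $\chi(\infty)=1$, at most one $\chi$ makes $\tau_i\otimes\chi$ geometrically trivial. For the others, the degree is $(2g_{\widetilde Y}-2)\dim\tau_i$ plus the degree of the Artin conductor. As $2g_{\widetilde Y}-2+2\deg\fc=4g-4+2\delta$, it suffices to show that the conductor is almost always at least $(\dim\tau_i)\,\nu^*\fc$.

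Let $w$ have multiplicity $e\ge1$ in $\nu^*\fc$, and let $\kappa$ be an irreducible constituent of $\tau_i$ on the inertia group at $w$. Suppose that $\kappa\otimes\chi$ and $\kappa\otimes\chi'$ both have conductor exponent less than $e\dim\kappa$. Then both are trivial if $e=1$, and both have slope less than $e-1$ if $e\ge2$. So $\chi/\chi'$, which occurs in $(\kappa\otimes\chi)\otimes(\kappa\otimes\chi')^\vee$, has exponent less than $e$ and is imprimitive. Hence such $\chi$ have proportion $O(1/q)$.
\end{proof}

\subsection{Moment calculations}

Let $\Theta_i(z)$ be $q^{-1/2}\Frob_q$ acting on $H^1$ of the middle extension of $\rho_i\otimes\eta_D$ to $X_{\bar k}$ in case (D), and of $\tau_i\otimes\chi$ to $\widetilde Y_{\bar k}$ in case (C). Its eigenvalues have absolute value $1$ \cite{Del}. In case (D) its size is the number $N_i\ge8$ of Theorem \ref{thm-D}. In the setting of Theorem \ref{thm-chi}, for primitive $\chi$, its size is the number $N_i$ given there.

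Let $t_i$ be the trace function of $\rho_i$ or $\tau_i$, and let $\eta$ be the quadratic character of $\Fq$. According to the case, put
\[S_i(D)=-q^{-1/2}\sum_{x\in X(\Fq)}t_i(x)\,\eta(D(x)),\qquad S_i(\chi)=-q^{-1/2}\sum_{y\in Y(\Fq)}t_i(y)\,\chi(y).\]
Here and in the next two proofs we omit a fixed finite set of points. In case (D) it is the support of $\fn$. In case (C) it is a $\sigma$-stable set containing the points above the zeros of $D$ and the ramification points of the $\tau_i$. By the trace formula, $S_i=\tr\Theta_i+O(q^{-1/2})$ for almost all $z$.

\begin{lemma}\label{wick}
Let $m\le4$ and $i_1,\dots,i_{2m}\in\{1,\dots,r\}$. Then $\E\prod_a\tr\Theta_{i_a}$ converges to the number of partitions of $\{1,\dots,2m\}$ into pairs $\{a,b\}$ with $i_a=i_b$.
\end{lemma}

\begin{proof}
We first enlarge the set over which we average. In case (D), $S_i(D)=O(1)$ for every $D\equiv u^2$, since a rank one twist of $\rho_i$ has no geometric invariants. The inequality on $\delta$ makes evaluation on any divisor of degree at most $8$, disjoint from $\fn$, surjective on this affine space of sections. In particular almost all such $D$ are squarefree, so we may average $\prod_aS_{i_a}$ over all of them. In case (C), the $S_i(\chi)$ are $O(1)$ except for at most $r$ characters. These contribute $O(q^{m-\dim G})=o(1)$, so we may average over all characters.

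Now expand the product. In case (D), the mean of $\prod_a\eta(D(x_a))$ vanishes unless the $x_a$ can be arranged in equal pairs, and then it is $1+O(1/q)$. In case (C), by Lemma \ref{relations}, the mean of $\prod_a\chi(y_a)$ is $1$ if the $y_a$ can be arranged in conjugate pairs, and $0$ otherwise. Only $O(q^{m-1})$ tuples admit more than one pairing.

Self-duality gives $t_j(x)=\overline{t_j(x)}$ in case (D), and $t_j(\sigma y)=\overline{t_j(y)}$ in case (C). So each pairing contributes
\[\prod_{\{a,b\}}\Bigl(q^{-1}\sum t_{i_a}\overline{t_{i_b}}\Bigr)+o(1).\]
By Schur's lemma and \cite{Del}, each factor tends to $1$ if $i_a=i_b$, and to $0$ otherwise.
\end{proof}

\begin{lemma}\label{indicator}
In case (C), $\E\tr(\Theta_i^2)\to-\epsilon_i$.
\end{lemma}

\begin{proof}
For almost all $\chi$,
\[\tr(\Theta_i^2)=-q^{-1}\sum_{y\in Y(\mathbb F_{q^2})}t_i(y)\,\chi(y+\Frob_qy)+o(1).\]
As before, we may average the sum over all $\chi$. By Lemma \ref{relations}, only the $y$ with $\Frob_qy=\sigma y$ survive. There are two of these above each inert point of $X(\Fq)$, so the mean is
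\[-q^{-1}\sum_{x\in X(\Fq)}(1-\eta_D(x))\tr(\Frob_x\mid\As\tau_i)+o(1).\]
The geometric Galois group of $E$ fixes exactly one line of $\As\tau_i$. On this line $\Gal(F)$ acts trivially if $\epsilon_i=1$, and by $\eta_D$ if $\epsilon_i=-1$. The claim follows from \cite{Del}.
\end{proof}

\subsection{Geometric preliminaries}

In each case we use a semisimple Tannakian category $\cT$ with the following properties.

\begin{enumerate}
\item[(T1)] For each object $M$ and almost all $z\in Z_q$, there is a vector space $M_z$ of dimension $\dim M$, on which $\Frob_q$ acts with eigenvalues of absolute value $1$. For any given objects and almost all $z$, its formation commutes, up to semisimplification, with sums, tensor products, duals, and symmetric and exterior powers. We write $t_M(z)$ for the trace.
\item[(T2)] There are invertible objects $\mathbf 1_\alpha$, indexed by a subgroup of the unit circle, with $\mathbf 1_\alpha\otimes\mathbf 1_\beta=\mathbf 1_{\alpha\beta}$ and $t_{\mathbf 1_\alpha}=\alpha^n$. Every other simple object has $\E\,t_M=o(1)$.
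\end{enumerate}

In case (D), let $\cT$ consist of the semisimple lisse sheaves, pure of weight $0$, on dense open subsets of the affine space $\{D\equiv u^2\}$ over $k$. We allow the open subset to shrink. The $\mathbf 1_\alpha$ are the geometrically constant sheaves of rank one, and (T2) is Deligne's theorem \cite{Del}.

In case (C) we use the following results of Forey, Fres\'an and Kowalski \cite[Chapters 1--3]{FFK}. They hold for any connected commutative algebraic group $G$ over $k$. Let $M$ be a perverse sheaf on $G$, and let $M_{(\chi)}$ be its twist by the character sheaf of a character $\chi$ of $G(\Fq)$.

\begin{enumerate}
\item[(a)] The Betti numbers of $M_{(\chi)}$ are bounded independently of $\chi$ and $q$, and $H^j_c(G_{\bar k},M_{(\chi)})$ vanishes outside a proportion $O(q^{-|j|})$ of characters. Outside a proportion $O(1/q)$, cohomology with and without supports agree, lie in degree $0$, and have a dimension independent of $\chi$. If that dimension is zero, $M$ is called \emph{negligible}.
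\item[(b)] Modulo negligible objects, the two convolutions $*_!$ and $*_*$ agree, and they make the perverse sheaves a neutral Tannakian category. The unit is the skyscraper at $0$. The dual is the pullback of the Verdier dual by inversion. The dimension is the one in (a).
\end{enumerate}

Let $\cT$ consist of the semisimple objects that are pure of weight $0$. It is closed under convolution, because $*_!$ does not raise weights and $*_*$ does not lower them. Put $M_\chi=H^0_c(G_{\bar k},M_{(\chi)})$. Then (T1) follows from (a), the K\"unneth formula and Poincar\'e duality.

The $\mathbf 1_\alpha$ are the rank one objects supported at $0$. If $M$ is any other simple object, its stalk at $0$ lies in negative degrees, and so has trace $O(q^{-1/2})$. By orthogonality, this trace is the mean over all $\chi$ of the alternating trace on $H^*_c(G_{\bar k},M_{(\chi)})$. By (a), the exceptional characters contribute
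\[O\Bigl(\sum_jq^{j/2}q^{-\max(1,|j|)}\Bigr)=O(q^{-1/2}).\]
This proves (T2).

The next lemma is the usual form of Deligne's equidistribution theorem in this setting.

\begin{lemma}\label{model}
Let $\cT_0$ be the Tannakian subcategory generated by finitely many objects of $\cT$, and let $K$ be a maximal compact subgroup of its group. There are a closed normal subgroup $K'$ and an element $\xi$, generating a dense subgroup of $K/K'$, with the following property. For any objects $A_1,\dots,A_m$ of $\cT_0$ and any continuous $f:\mathbb C^m\to\mathbb C$,
\[\E f(t_{A_1},\dots,t_{A_m})=\int_{\xi^nK'}f\bigl(\tr(h\mid A_1),\dots,\tr(h\mid A_m)\bigr)\,dh+o(1).\]
\end{lemma}

\begin{proof}
The $\mathbf 1_\alpha$ in $\cT_0$ form a group of characters of $K$. Let $K'$ be their common kernel. By Pontryagin duality, some $\xi$ acts on each $\mathbf 1_\alpha$ by $\alpha$, and it generates a dense subgroup of $K/K'$. No other irreducible representation has $K'$-invariants, so no other irreducible character has nonzero integral over $\xi^nK'$. By (T1) and (T2), the formula holds when $f$ is a polynomial in the coordinates and their conjugates. All the traces are bounded, so the Stone--Weierstrass theorem finishes the proof.
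\end{proof}

\section{Reduction of the absolute values to \texorpdfstring{$L$}{L}-functions}

\begin{prop}\label{wald}
Under the hypotheses of Theorem \ref{thm-D} or \ref{thm-chi}, there are constants $c_{i,q}>0$ such that, for almost all $z$,
\[|P_i(z)|^2=c_{i,q}^2\det(1-\Theta_i(z))\qquad\text{and}\qquad\det(-\Theta_i(z))=1.\]
\end{prop}

\begin{proof}
Drop the index $i$, work over $F\Fq$, and let $\pi$ be the representation generated by $\phi$. In case (D) put $\chi=1$, and define $E$ and $T$ from the varying $D$. Write $[T]$ for the adelic quotient of $T$.

We use Waldspurger's formula \cite{Wal}, proved over function fields of odd characteristic in \cite{CW}. For a pure tensor $\phi'\in\pi$ and a Haar measure $\prod_vdt_v$ on $T(\mathbb A)$, it states that
\[\Bigl|\int_{[T]}\phi'\chi\Bigr|^2=C\,\frac{\vol[T]}{L(1,\eta_D)}\,L(\tfrac12,\pi_E\otimes\chi)\prod_v\alpha_v,\]
where $C>0$ depends only on $\pi$ and $\|\phi'\|$, and
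\[\alpha_v=\frac{L_v(1,\eta_D)\,L_v(1,\operatorname{Ad}\pi)}{\zeta_v(2)\,L_v(\frac12,\pi_E\otimes\chi)}\,I_v,\qquad I_v=\int_{T(F_v)}\frac{\langle t\phi'_v,\phi'_v\rangle}{\langle\phi'_v,\phi'_v\rangle}\,\chi(t)\,dt_v.\]
Give $U_v(c_v)$ volume $1$. Take for $\phi'$ the translate of $\phi$ determined by the pair $\nu_*\cO(-\mathfrak N)\subset\nu_*\cO$. The integral on the left is then $P$, and $\vol[T]=|\Cl(D)|$. The ratio $|\Cl(D)|/L(1,\eta_D)$ does not depend on $z$. This is clear in case (C), and in case (D) the class number formula gives the value $2q^{g-1+\delta}$.

We check that $\prod_v\alpha_v$ is positive and independent of $z$, taking $\chi$ primitive in case (C). The normalization makes $\alpha_v=1$ wherever all the data are unramified. Three other kinds of place occur. When $\pi_v$ is unramified, write $\Phi(j)$ for the value of its spherical function at distance $j$ in the tree, $a^{\pm1}$ for its Satake parameters, and $Q$ for the norm of $v$.

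Suppose $D$ has a simple zero at $v$. Then $T(F_v)/U_v(0)$ has order two. If $e=\pm1$ is the value of $\chi$ on its generator, then
\[I_v=1+e\Phi(1)=\frac{(1+eaQ^{-1/2})(1+ea^{-1}Q^{-1/2})}{1+Q^{-1}}.\]
Since $L_v(\frac12,\pi_E\otimes\chi)^{-1}=(1-eaQ^{-1/2})(1-ea^{-1}Q^{-1/2})$, we get $\alpha_v=1$.

Suppose $v$ divides the level. Then $T$ is the diagonal torus, $\phi'_v$ is the new vector, and $\chi$ is unramified. Let $W$ be the normalized new vector in the Kirillov model. We have
\[I_v=\Bigl|\int W\chi\Bigr|^2\big/\|W\|^2=L_v(\tfrac12,\pi_E\otimes\chi)\big/\|W\|^2.\]
So $\alpha_v$ is positive and independent of $z$.

Suppose $v\mid\fc$, which happens only in case (C). Let $x$ and $x'$ be the vertices given by the orders of conductor exponents $c_v$ and $c_v-1$. The lattices of conductor exponent less than $c_v$ form a $T(F_v)$-stable subtree, and $x$ lies outside it, adjacent to $x'$. If $t\notin U_v(c_v-1)$, then $tx'\ne x'$, and so $d(x,tx)=d(x',tx')+2$. This depends only on $t$ modulo $U_v(c_v-1)$, so these $t$ contribute nothing by primitivity. The remaining $t$ give $I_v=1-\Phi(2)>0$. Also $L_v(\frac12,\pi_E\otimes\chi)=1$.

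In case (C), $L(\frac12,\pi_E\otimes\chi)=\det(1-\Theta)$. In case (D), $L(\frac12,\pi_E)=L(\frac12,\rho)\det(1-\Theta)$, and the first factor is nonzero. It is positive by the Riemann hypothesis. This proves the first identity.

At every place, either $E$ splits or $\rho$ is unramified. So the local Langlands parameter of $\rho\otimes\operatorname{Ind}\chi$ has the form $W_v\oplus W_v^\vee$, with root number $\det W_v(-1)=\eta_{D,v}(-1)$. The global root number is therefore $1$. In case (D), $\rho$ itself has root number $1$, because $L(\frac12,\rho)\neq0$. Hence $\det(-\Theta)=1$ in both cases.
\end{proof}

\section{Sheaf construction}

\begin{lemma}\label{Lsheaf}
There are objects $V_1,\dots,V_r$ of $\cT$ such that, for almost all $z$, Frobenius on $(V_i)_z$ has the same characteristic polynomial as $\Theta_i(z)$.
\end{lemma}

\begin{proof}
In case (D), consider the product of $X$ with the space of squarefree $D\equiv u^2$. Tensor the middle extension of $\rho_i$ with the Kummer sheaf of $y^2=D$, extended by zero. On each fiber this is the middle extension of $\rho_i\otimes\eta_D$. Its first direct image, twisted by $(1/2)$, is lisse on a dense open set and pure of weight $0$. Take its semisimplification.

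In case (C), let $\iota:Y^\circ\to G$ send $y$ to $[y-\infty]$. This map is nonconstant. It extends to no further point of $\widetilde Y$, because primitive characters are ramified at all those points. So it is finite. If $\mathcal F_i$ is the middle extension of $\tau_i$ to $Y^\circ$, then $\iota_*\mathcal F_i[1](1/2)$ is perverse and pure of weight $0$. Take its semisimplification. By (a), for almost all $\chi$ the cohomology of the twist of $\mathcal F_i$ on $Y^\circ$ is the same with and without supports. It is then the cohomology of the middle extension to $\widetilde Y$.
\end{proof}

We next realize the periods in $\cT$, through the geometric reading of the Fourier expansion used by Drinfeld \cite{Dri}. Drop the index $i$, and write $L(s,\rho)=\sum_A\lambda(A)q^{-s\deg A}$, where $A$ runs over effective divisors.

Given a pair $\cE'\subset\cE$, choose a line subbundle $\cM$ of $\cE$ that is contained in $\cE'$. One exists over any base field: by the theory of elementary divisors, $\cE'$ contains a member of a basis of $\cE$ over the semilocal ring at the level, and we saturate the line it spans. Let $\mathcal Q=\cE/\cM$, let $e\in H^1(\cM\otimes\mathcal Q^{-1})$ be the extension class, and let $d$ be the degree of $\Omega\otimes\mathcal Q\otimes\cM^{-1}$. The choice of $\cM$ represents the pair by an upper triangular adelic matrix, at which the Fourier expansion of the newform \cite{Wei} reads
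\begin{equation}\label{fourier}
\phi(\cE'\subset\cE)=q^{-d/2}\sum_{0\ne a\in H^0(\Omega\otimes\mathcal Q\otimes\cM^{-1})}\lambda(\operatorname{div}a)\,\psi\bigl(\tr_{\Fq/k}\langle a,e\rangle\bigr).
\end{equation}
Here $\psi$ is a fixed nontrivial additive character of $k$, and the pairing is Serre duality. The $\lambda(A)$ are real, so the substitution $a\mapsto-a$ shows that $\phi$ is real.

\begin{lemma}\label{geometric}
Let $B$ be a variety over $k$ carrying a flat family of pairs $\cE'\subset\cE$. There is a mixed complex on $B$, with integer weights, whose trace function on $B(\Fq)$ is $b\mapsto\phi(\cE'_b\subset\cE_b)$ for every $q$.
\end{lemma}

\begin{proof}
By noetherian induction and extension by zero, we may shrink $B$ to a nonempty open subset. So we may assume that a subbundle $\cM$, chosen at the generic point, spreads out over $B$. We may also assume that the spaces $H^0$ in \eqref{fourier} form a vector bundle. The complement of its zero section maps to the symmetric power $X^{(d)}$ by $\operatorname{div}$, and to $\mathbb A^1$ by pairing with $e$.

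On $X^{(d)}$, $\lambda$ is the trace function of the symmetric external power of the middle extension of $\rho$. Pull back this sheaf and the Artin--Schreier sheaf, tensor them, push forward to $B$ with compact supports, and twist by $(d/2)$. The trace formula gives \eqref{fourier}.
\end{proof}

\begin{prop}\label{Psheaf}
There are finitely many simple objects $A_j$ of $\cT$, independent of $q$, and complex numbers $a_{ij}(q)$, such that $P_i(z)=\sum_ja_{ij}(q)\,t_{A_j}(z)$ for almost all $z$.
\end{prop}

\begin{proof}
Fix a large integer $d$. Let $P_i^{(d)}$ be the sum defining $P_i$, taken over the effective divisors of degree $d$ on the smooth locus of $Y_D$ instead of over classes. By Riemann--Roch, each class whose degree has the parity of $d$ is represented by the same positive number of divisors. This number does not depend on $z$. So $P_i$ is a linear combination of $P_i^{(d)}$ and $P_i^{(d+1)}$, with coefficients depending only on $q$.

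In case (D), apply Lemma \ref{geometric} to the variety of pairs consisting of a squarefree $D$ and a divisor on $Y_D$. Pushing forward shows that $P_i^{(d)}$ is the trace function of a fixed mixed complex on the space of $D$. In case (C), apply the lemma to $(Y^\circ)^{(d)}$, and push forward to $G$. Then $P_i^{(d)}(\chi)$ is the trace on the cohomology of the twist by $\chi$ of a fixed mixed complex.

Decompose these complexes into simple perverse constituents. For almost all $z$, the constituents with smaller support contribute nothing in case (D), and the negligible ones contribute nothing in case (C). The others give objects of $\cT$ after a Tate twist.
\end{proof}

\section{Monodromy calculation}

Let $\cT_0$ be generated by $V_1,\dots,V_r$ and any finite set of further objects. Let $K$, $K'$ and $\xi$ be as in Lemma \ref{model}. Put $N_i=\dim V_i$, which is at least $8$ (in case (C), by Lemma \ref{degree}). Define $K_i$ as in Theorem \ref{thm-L} in case (C), and put $K_i=O(N_i)$ in case (D).

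We use the following theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT}. Let $\mathcal G$ be $O(V)$ or $Sp(V)$, where $V$ is a complex vector space of dimension at least $7$. Let $H\subset\mathcal G$ be a closed subgroup with reductive identity component. If $H$ and $\mathcal G$ have the same invariants in $V^{\otimes8}$, then $H$ contains the identity component of $\mathcal G$.

\begin{prop}\label{monodromy}
In suitable bases of the $V_i$, the group $K$ maps into $\prod_iK_i$, and the image of $K'$ contains the identity component of this product.
\end{prop}

\begin{proof}
For any object $W$ of $\cT_0$, Lemma \ref{model} gives $\E\,t_W=\tr(\xi^n\mid W^{K'})+o(1)$. The trace is an almost periodic function of $n$, so it is constant if it converges. Thus if $\E\,t_W\to w$, then $\dim W^{K'}=w$ and $K$ acts trivially on $W^{K'}$. By Lemma \ref{wick}, the spaces of $K'$-invariants in
\[V_i^{\otimes2},\qquad V_i^{\otimes8},\qquad V_i^{\otimes2}\otimes V_j^{\otimes2}\quad(i\ne j)\]
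have dimensions $1$, $105$ and $1$, and they are fixed by $K$.

The trace of $\Theta_i$ is real, so the same reasoning shows that $V_i\otimes V_i^\vee$ has one invariant. Hence $V_i$ is irreducible under $K'$, and $K$ preserves a nondegenerate bilinear form on it. In case (C), Lemma \ref{indicator} computes the difference between the numbers of invariants in $\operatorname{Sym}^2V_i$ and $\bigwedge^2V_i$, so the form has sign $-\epsilon_i$. In case (D), it is the cup product on $H^1$ of a symplectic sheaf, and so it is symmetric. Thus $K$ maps into $K_i$.

Since $N_i\ge8$, the invariants of $K_i$ in $V_i^{\otimes8}$ have a basis indexed by the $105$ pairings of eight letters. We apply the theorem of Guralnick and Tiep to the Zariski closure of the image of $K'$. It shows that $\operatorname{Lie}K'$ surjects onto each of the simple algebras $\operatorname{Lie}K_i$.

Suppose it does not surject onto their sum. By Goursat's lemma, two of the surjections have the same kernel. Then $\operatorname{Lie}K_i\cong\operatorname{Lie}K_j$ as representations of $K'$, for some $i\ne j$. But $V_i^{\otimes2}$ contains both the trivial representation and the self-dual adjoint representation. So $V_i^{\otimes2}\otimes V_j^{\otimes2}$ would have at least two invariants, a contradiction.
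\end{proof}

\begin{lemma}\label{spin}
Let $N\ge5$ and $h\in\Spin(N)$. Let $f$ be a matrix coefficient of a finite-dimensional representation of $\Spin(N)$. If $|f|$ is constant, then $f$ is constant. If $|f(x)|=|\Delta_N(hx)|$ for all $x$, then $f(-x)=-f(x)$.
\end{lemma}

\begin{proof}
The matrix coefficients form the coordinate ring of the complex spin group. That group is semisimple and simply connected, so the ring is factorial and its units are constants \cite{Pop}. Complex conjugation of functions on the compact group is a ring automorphism. The first claim follows, since $f\bar f$ is constant.

We show that $\Delta_N$ is prime. The group is connected and has no nontrivial characters, so each prime factor of $\Delta_N$ is a class function. A nonconstant class function restricts to a nonunit on the maximal torus, because a unit invariant under the Weyl group is constant. On the torus, $\Delta_N$ is a constant times $\prod_j(z_j^{1/2}+z_j^{-1/2})$, and its divisor is the reduced sum of the loci $z_j=-1$. Each locus is irreducible, because $z_j$ is primitive in the weight lattice, and the Weyl group permutes them transitively. So $\Delta_N$ has just one prime factor.

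Therefore $f_0(x)=\Delta_N(hx)$ is prime, and $\bar f_0=f_0$. The equation $f\bar f=f_0^2$ forces $f$ to be a constant multiple of $f_0$, which is odd.
\end{proof}

\begin{prop}\label{flip}
Suppose that every $K_i$ is orthogonal. Let $\gamma\in K$, and let $p_1,\dots,p_r$ be linear combinations of characters of $K$. Assume that for all $i$ and all $h\in\gamma K'$,
\[|p_i(h)|^2=\det(1-h\mid V_i)\qquad\text{and}\qquad\det(-h\mid V_i)=1.\]
Then the distribution of $(p_1,\dots,p_r)$ on $\gamma K'$ is invariant under changing the sign of any one coordinate.
\end{prop}

\begin{proof}
The algebra $\operatorname{Lie}K'$ is reductive, so its surjection onto $\bigoplus_j\mathfrak{so}(N_j)$ splits. For each $i$ we get a homomorphism $\beta_i:\Spin(N_i)\to K'$ that acts on $V_i$ through the standard representation, and trivially on the other $V_j$.

Fix $h\in\gamma K'$, and consider the functions $f_j(x)=p_j(h\beta_i(x))$. If $j\ne i$, then $|f_j|$ is constant. If $\tilde h\in\Spin(N_i)$ lifts the element $-h|_{V_i}$ of $SO(N_i)$, then $|f_i(x)|=|\Delta_{N_i}(\tilde hx)|$. By Lemma \ref{spin}, right translation by $\beta_i(-1)$ negates $p_i$ and fixes the other $p_j$. It also preserves the measure on $\gamma K'$.
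\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-L}]
The representation $\tau_i\otimes\chi$ is conjugate self-dual of sign $\epsilon_i$, so its induction to $\Gal(F\Fq)$ preserves a bilinear form of that sign \cite[Section 3]{GGP}. By Poincar\'e duality, $\Theta_i(\chi)$ preserves a form of sign $-\epsilon_i$. So, for almost all $\chi$, its semisimplification is conjugate into $K_i$.

A conjugacy class of $K_i$ is determined by its characteristic polynomial, whose coefficients are, up to sign, the traces on the $\bigwedge^aV_i$. By Lemma \ref{model}, the mean of $f-f^\circ$ differs by $o(1)$ from its integral over the image of $\xi^nK'$. By Proposition \ref{monodromy}, the measure on this image is invariant under the identity component of $\prod_iK_i$. So the integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-D} and \ref{thm-chi}]
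The last paragraph applies in case (D) as well. Since $\det(-\Theta_i)=1$, the characteristic polynomials of the $-\Theta_i$ are in the limit distributed as those of independent Haar-random elements of the groups $SO(N_i)$. By Proposition \ref{wald}, $(|P_i|/c_{i,q})_i$ converges in distribution to $(|\Delta_{N_i}(h_i)|)_i$.

To study the signs, include the objects $A_j$ of Proposition \ref{Psheaf} among the generators of $\cT_0$. For almost all $z$ we can write
\[P_i(z)/c_{i,q}=\sum_jb_{ij}(q)\,t_{A_j}(z).\]
We claim that the $b_{ij}(q)$ can be taken to be bounded. Twisting by $\mathbf 1_\alpha$ multiplies a trace by $\alpha^n$, so we may assume that no two of the $A_j$ are twists of each other. By (T1) and (T2),
\[\E\,t_{A_j}\overline{t_{A_l}}=o(1)\quad(j\ne l),\qquad\E\,|t_{A_j}|^2=\sum_{\alpha\,:\,A_j\otimes\mathbf 1_\alpha\cong A_j}\alpha^n+o(1).\]
The last sum runs over a finite group, so it is zero or a positive integer. If it is zero, then $t_{A_j}=\alpha^nt_{A_j}$ for some $\alpha$ with $\alpha^n\ne1$. In that case $t_{A_j}$ vanishes for almost all $z$, and we put $b_{ij}(q)=0$. The Gram matrix of the remaining $t_{A_j}$ has all eigenvalues at least $1-o(1)$. Since $|P_i|/c_{i,q}\le2^{N_i/2}$ for almost all $z$, the claim follows.

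Any sequence of admissible $q$ now has a subsequence along which $b_{ij}(q)\to b_{ij}$ and $\xi^n\to\gamma\in K$. Put $p_i(h)=\sum_jb_{ij}\tr(h\mid A_j)$. By Lemma \ref{model}, along this subsequence the tuple
\[\bigl(P_i/c_{i,q},\ \det(1-\Theta_i),\ \det(-\Theta_i)\bigr)_i\]
converges in distribution to
\[\bigl(p_i(h),\ \det(1-h\mid V_i),\ \det(-h\mid V_i)\bigr)_i,\]
with $h$ uniform in $\gamma K'$. The identities of Proposition \ref{wald} pass to the limit. They hold for almost every $h\in\gamma K'$, and hence for every $h$ by continuity. Proposition \ref{flip} shows that the limiting distribution of $(P_i/c_{i,q})_i$ is invariant under each change of sign.

In case (D) the periods are real, because the $\phi_i$ are real. They are also real in case (C) when the $\rho_i$ are unramified, because $\nu_*M\cong\nu_*\sigma^*M$ and $\sigma$ acts on $\Cl(D)$ by inversion. A distribution on $\mathbb R^r$ that is invariant under all changes of sign is determined by the distribution of the absolute values. So in these cases every subsequential limit is the distribution of $(\Delta_{N_i}(h_i))_i$, which proves convergence. Finally, $\Delta_N$ vanishes on a set of measure zero, so each sign pattern has limiting proportion $2^{-r}$.
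\end{proof}

\end{document}
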